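\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dip}{\upsilon}
\newcommand{\eps}{\varepsilon}

\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}

\title[The hydrodynamic limit of the Camassa--Holm flow]{The hydrodynamic limit of the conservative Camassa--Holm flow}
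\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on large scales of space and time, global conservative solutions of the Camassa--Holm equation with bounded energy per unit length are governed by the kinetic equation of a peakon--antipeakon gas. We determine all densities of states that occur and show that the kinetic equation has exactly one global weak solution for each of them. In particular, the weak zero dispersion limit exists for all initial data in $H^1$ and all times.
\end{abstract}

\maketitle

\section{Introduction}

The Camassa--Holm equation
\begin{equation}\label{eqnCH}
 u_t-u_{xxt}+3uu_x=2u_xu_{xx}+uu_{xxx}
\end{equation}
is a model for shallow water waves \cite{caho93} in which complete integrability and wave breaking occur together. Its solitary waves $c\,\E^{-|x-ct|}$ are called peakons for $c>0$ and antipeakons for $c<0$. When a peakon meets an antipeakon, the slope of $u$ becomes unbounded and energy accumulates at one point. The {\em global conservative solutions} of \cite{brco07,hora07} continue past such events. They are pairs $(u,\mu)$ with
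\begin{equation}\label{eqnmu}
 d\mu=(u^2+u_x^2)\,dx+d\dip,
\end{equation}
where the non-negative measure $\dip$ records the concentrated energy.

Extending work of Beals, Sattinger and Szmigielski \cite{besasz00}, Eckhardt and Kostenko \cite{ecko14} found that integrability survives the collisions. They showed that the spectral data of
\begin{equation}\label{eqnSP}
 -f''+\frac14 f=z\,\omega f+z^2\dip f,\qquad \omega=u-u_{xx},
\end{equation}
linearize the conservative multi-peakon flow. This has since been carried over to much larger classes of solutions \cite{checko25,ec17,ecko23}. An eigenvalue $\lambda$ corresponds to a peakon with velocity $1/(2\lambda)$, and for suitable decaying data these peakons separate as $t\to\infty$; see \cite{ecte13}.

Such asymptotics describe a solution once its interactions are over. They do not apply when about $1/\eps$ peakons and antipeakons fill an interval of length about $1/\eps$ and are observed for times of the same order. In the variables $X=\eps x$ and $T=\eps t$, one then expects a closed equation for the {\em density of states} $\rho(X,T)$, the measure which counts eigenvalues per unit length. The prescription of Zakharov \cite{za71}, El \cite{el03} and El and Kamchatnov \cite{elka05}, applied to the phase shift of two peakons, predicts the {\em kinetic equation}
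\begin{equation}\label{eqnKin}
 \rho_T+(v\rho)_X=0,\qquad
 v(\lambda)=\frac{1}{2\lambda}+2\int\log\Bigl|1-\frac{\lambda}{\kappa}\Bigr|\,\bigl(v(\kappa)-v(\lambda)\bigr)\,d\rho(\kappa).
\end{equation}
Equations of this form are also the basis of generalized hydrodynamics \cite{becodefa16,cadoyo16}.

Rigorous derivations of such equations are known for hard rods \cite{bodosu83} and the box-ball system \cite{crsa21}. Very recently, Aggarwal and Nicoletti \cite{agni26} obtained one for the Toda lattice with a class of rough initial data, after Aggarwal \cite{ag25} had treated effective velocities in thermal equilibrium. For equations of Korteweg--de Vries type, we mention the work on a trial soliton in a condensate \cite{gigr23} and on soliton positions in a dense gas \cite{do26}. Concerning the limit equations themselves, H\"ubner and Doyon \cite{hudo24} proved existence and uniqueness under a contraction condition which excludes most soliton gases. We know of no derivation of~\eqref{eqnKin} and of no well-posedness result for it.

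The same change of variables turns~\eqref{eqnCH} into
\begin{equation}\label{eqnCHeps}
 w_T+3ww_X=\eps^2\bigl(w_{XXT}+2w_Xw_{XX}+ww_{XXX}\bigr),
\end{equation}
so that the question contains the {\em zero dispersion limit}. For the Korteweg--de Vries equation, this limit is the subject of the theory of Lax and Levermore \cite{lale83}; see also \cite{devezh97,ve85}. For~\eqref{eqnCHeps}, the behavior after the first shock has been studied through Whitham equations and numerically \cite{abgr05,abgrkl10,grpiti09}, and convergence is known if a dominant viscosity is added \cite{coka06}.

The aim of this article is to prove that {\em the kinetic equation~\eqref{eqnKin} is the hydrodynamic limit of the conservative Camassa--Holm flow}. We consider arbitrary families of solutions whose initial energy per unit length is uniformly bounded, and we define the density of states by counting Dirichlet eigenvalues of~\eqref{eqnSP} on intervals with length of order $1/\eps$. The results are as follows.
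\begin{enumerate}
\item If the density of states exists at $T=0$, which is always true along a subsequence, then it exists for all $T$ and solves~\eqref{eqnKin}. It determines the weak limits of $u$ and $\mu$ (Theorem~\ref{thmHL}).
\item The densities of states that occur are exactly those which vanish on a fixed neighborhood of $\lambda=0$ and satisfy $\frac12+\int\log|1-\lambda/\kappa|\,d\rho(\kappa)\geq0$. Each of them is attained by multi-peakons (Theorem~\ref{thmIP}) and is the initial value of exactly one global weak solution of~\eqref{eqnKin} (Corollary~\ref{corWP}).
\item The conservative solutions of~\eqref{eqnCHeps} have a weak limit for all initial data in $H^1$ and all times (Corollary~\ref{corZD}). Step-like solutions of~\eqref{eqnCH} have a weak self-similar limit as $t\to\infty$, whatever the signs of the two limiting values (Corollary~\ref{corStep}).
\end{enumerate}
All these limits are given by a boundary value problem for one harmonic function, in which $X$ and $T$ are parameters (Theorem~\ref{thmUniq}). We need no randomness, no sign condition, no smallness of the density and no information on individual eigenvalues or norming constants.

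The proof rests on one observation. Let $h(p,z)$ be the rescaled logarithm of the modulus of the Weyl solution at the space-time point $p$. The Lax pair provides a transfer matrix between any two points $p$ and $q$, and its exponential growth rate is $|h(p,z)-h(q,z)|$. As the transfer matrix is analytic across the spectrum, {\em this absolute value is subharmonic in $z$}. For $q$ close to $p$, this property is the second equation in~\eqref{eqnKin}. For $q$ running through the initial line, it determines $h(p,\cdot\,)$. Several ingredients have well-known antecedents. These are the subharmonicity of Lyapunov exponents \cite{crsi83}, the modulation equations as a conservation law for the quasi-momentum \cite{flfomc80}, Weyl solutions and Dirichlet spectra in the zero dispersion limit \cite{erlezh97,le98}, and potential theory for soliton gases \cite{kuto21}.

The article is arranged as follows. Section~\ref{secGCS} recalls conservative solutions and constructs the transfer matrix, and Section~\ref{secWS} contains uniform estimates for the Weyl solutions. In Section~\ref{secKE} we prove uniqueness for the kinetic equation. The inverse problem for the density of states is solved in Section~\ref{secIP} by means of the inverse spectral theorem of \cite{ecko14}. Section~\ref{secHL} contains the limit theorem and its consequences. In Appendix~\ref{App} we compute the limit for a step at which peakons and antipeakons collide.

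\section{Global conservative solutions}\label{secGCS}

For $K>0$, let $\cD_K$ be the set of pairs $(u,\mu)$ of the form~\eqref{eqnmu}, with real-valued $u\in H^1_\loc(\R)$ and $\dip\geq0$, such that $\mu([x,x+1])\leq K$ for all $x\in\R$. For such a pair, both $u$ and the pressure
\[
 P(x)=\frac14\int_\R\E^{-|x-s|}\bigl(u(s)^2ds+d\mu(s)\bigr)
\]
are bounded in terms of $K$. We will use conservative solutions only through their Lagrangian description.

\begin{definition}\label{defSol}
A family $(u(\,\cdot\,,t),\mu(\,\cdot\,,t))$, $t\in\R$, is a {\em global conservative solution} if it stays in some $\cD_K$ on each bounded time interval and there are real functions $y$, $U\in C^1(\R;W^{1,1}_\loc)$, $n\in C^1(\R;L^1_\loc)$ and $\Pi$, $Q\in C(\R;W^{1,1}_\loc)$ of time and a label $\xi\in\R$ such that the following holds for every $t$.
\begin{enumerate}
\item The function $y$ is non-decreasing and onto, $U=u\circ y$, $\Pi=P\circ y$, $n\geq0$, $U_\xi^2\leq ny_\xi$, and $\mu$ is the image of $(U^2y_\xi+n)\,d\xi$ under $y$.
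\item One has $y_t=U$, $U_t=-Q$ and
\[
 n_t=2(U^2-\Pi)U_\xi,\qquad \Pi_\xi=Qy_\xi,\qquad Q_\xi=(\Pi-U^2)y_\xi-\frac n2.
\]
\end{enumerate}
\end{definition}

The solutions of Holden and Raynaud \cite{hora07} (see also \cite[Section~2]{grhora13}) are of this kind, with $n=H_\xi-U^2y_\xi$ in their notation. They exist whenever $u(\,\cdot\,,0)\in H^1(\R)$ and $\dip(\,\cdot\,,0)$ is finite and singular, and they include the multi-peakon solutions. The definition also covers the periodic solutions of \cite{hora08} and the solutions with non-zero limits at $\pm\infty$ of \cite{grhora12a}. Since $\dip$ need not be singular, it covers the two-component system \cite{grhora12b} as well.

A function $f\in H^1_\loc(\R)$ solves~\eqref{eqnSP} if $f^{[1]}=f'-zu_xf$ has a left-continuous representative of locally bounded variation with
\begin{equation}\label{eqnQD}
 df^{[1]}=\Bigl(\Bigl(\frac14-zu\Bigr)f-zu_xf'\Bigr)dx-z^2f\,d\dip.
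\end{equation}
For given values of $f$ and $f^{[1]}$ at one point there is a unique solution, and it is entire in $z$; see \cite{ecko17}. For $z\in\C^\times=\C\backslash\{0\}$, we write the Lax pair in the form
\[
 A=\begin{pmatrix} zU_\xi & zy_\xi\\ (\frac{1}{4z}-U)y_\xi-zn & -zU_\xi\end{pmatrix},\qquad
 B=\begin{pmatrix} 0 & -\frac12\\ \Pi-U^2+\frac{U}{2z}-\frac{1}{8z^2} & 0\end{pmatrix}.
\]
The point of this form is that $B$ stays bounded during collisions. Let $\xi(x,t)$ be the smallest label with $y(\xi,t)=x$.

\begin{lemma}\label{lemLax}
For every value prescribed at one point, the system
\begin{equation}\label{eqnLax}
 \Psi_\xi=A\Psi,\qquad \Psi_t=B\Psi
\end{equation}
has a unique solution $\Psi=(F,G)^\top$ on $\R^2$, which is analytic in $z\in\C^\times$. There is a continuous function $f$ on $\R^2$, solving~\eqref{eqnSP} at each time, such that $F(\xi,t)=f(y(\xi,t),t)$ and $zG(\xi(x,t),t)=f^{[1]}(x,t)$.
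\end{lemma}

\begin{proof}
The matrix $A_t-B_\xi+AB-BA$ has trace zero. Using $y_t=U$, $U_t=-Q$ and $\Pi_\xi=Qy_\xi$, one finds that its upper right entry vanishes and that its first column consists of
\[
 z\Bigl(-Q_\xi+(\Pi-U^2)y_\xi-\frac n2\Bigr)\quad\text{and}\quad -z\bigl(n_t-2(U^2-\Pi)U_\xi\bigr).
\]
Hence this matrix is zero. Solve the second equation in~\eqref{eqnLax} for the given label and then the first one for each $t$. The function $Z=\Psi_t-B\Psi$ satisfies $Z_\xi=AZ$ and vanishes at the given label, so $Z=0$.

On intervals where $y(\,\cdot\,,t)$ is constant we have $U_\xi=0$, so $F$ is constant there too. This defines $f$, which is continuous because $(\xi,t)\mapsto(y,t)$ is a proper continuous surjection. The substitution $x=y(\xi,t)$ in the integrated form of $\Psi_\xi=A\Psi$ gives $f'=z(u_xf+G)$ and~\eqref{eqnQD}.
\end{proof}

For $p=(x,t)$ and $q=(x',t')$, the {\em transfer matrix} $\cT(z,p,q)$ is the matrix which maps $\Psi(\xi(x',t'),t')$ to $\Psi(\xi(x,t),t)$ for all solutions of~\eqref{eqnLax}. It is analytic on $\C^\times$ and has determinant one. If the solution stays in $\cD_K$ between the two times, then
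\begin{equation}\label{eqnTbound}
 0\leq\log\|\cT(z,p,q)\|\leq C_K\bigl(|z|+|z|^{-2}\bigr)\bigl(|p-q|+1\bigr).
\end{equation}
To see this, apply Gronwall's lemma first along the characteristic through $q$ and then at time $t$, using that $U$ and $\Pi$ are bounded and that $2|U_\xi|\leq n+y_\xi$.

\section{The Weyl solutions}\label{secWS}

We begin with a fixed pair $(u,\mu)\in\cD_K$. Let $J$ be one of the intervals $(-\infty,x)$, $[x,\infty)$ or $\R$. On $H^1(J)$ we use the norm $\|f\|_J^2=\int_J|f'|^2+\frac14|f|^2dx$ and the form
\[
 b_{z,J}(f,\varphi)=\int_J\Bigl(f'\bar\varphi'+\frac14f\bar\varphi\Bigr)dx-z\int_J\bigl(uf\bar\varphi+u_x(f\bar\varphi)'\bigr)dx-z^2\int_Jf\bar\varphi\,d\dip.
\]
By the Sobolev inequality on unit intervals, the last two integrals are bounded by $C_K\|f\|_J\|\varphi\|_J$. Thus there is a $\delta=\delta(K)>0$ such that $\re b_{z,J}(f,f)\geq\frac12\|f\|_J^2$ for $|z|\leq\delta$. For non-real $z$ we have
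\begin{equation}\label{eqnIm}
 \im\frac{b_{z,J}(f,f)}{z}=\Bigl(\|f\|_J^2+|z|^2\int_J|f|^2d\dip\Bigr)\im\frac1z.
\end{equation}
Consequently, $|b_{z,J}(f,f)|\asymp\|f\|_J^2$ for $z\in\Omega_\delta$, where
\[
 \Sigma_\delta=\{\lambda\in\R:|\lambda|\geq\delta\},\qquad \Omega_\delta=\C\backslash\Sigma_\delta.
\]
Here and in the rest of this section, constants depend only on $K$ and $z$, locally uniformly in $z$.

Let $D(z,x,x')$ be the value at $x'$ of the solution of~\eqref{eqnSP} with $f(x)=0$ and $f^{[1]}(x)=1$. The zeros of this entire function, counted with multiplicity, are the {\em Dirichlet eigenvalues} on $[x,x']$. By the above, they lie in $\Sigma_\delta$.

\begin{lemma}\label{lemWeyl}
For $z\in\Omega_\delta$ there is, up to scalar multiples, exactly one non-trivial solution $f_\pm$ of~\eqref{eqnSP} which is in $H^1$ near $\pm\infty$. It has no zeros, the function $m_\pm=f_\pm^{[1]}/f_\pm$ is analytic in $z$, and
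\begin{equation}\label{eqnm}
 |m_\pm|\leq C,\qquad |m_--m_+|\geq\frac1C,\qquad
 \Bigl|\frac{f_-(x)}{f_-(x')}\Bigr|+\Bigl|\frac{f_+(x')}{f_+(x)}\Bigr|\leq C\E^{-\frac{x'-x}{C}}
\end{equation}
for $x\leq x'$. If $x'-x$ exceeds a suitable constant, then
\begin{equation}\label{eqnD}
 \log|D(z,x,x')|=\log|f_-(x')/f_-(x)|+\OO(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $J=(-\infty,x)$. By~\eqref{eqnQD}, a function $f\in H^1(J)$ is a solution with $f^{[1]}(x)=a$ if and only if $b_{z,J}(f,\varphi)=a\bar\varphi(x)$ for all $\varphi\in H^1(J)$. The Lax--Milgram theorem gives exactly one such function. It is analytic in $z$ and satisfies $\|f\|_J\asymp|a|$. Taking $\varphi=f$, we obtain
\begin{equation}\label{eqnEquiv}
 |f_-^{[1]}(x)|\asymp|f_-(x)|\asymp\|f_-\|_{(-\infty,x)}.
\end{equation}
The derivative of $\|f_-\|^2_{(-\infty,x)}$ is at least $\frac14|f_-(x)|^2$, so~\eqref{eqnEquiv} implies exponential growth. The same arguments apply to $f_+$ on $[x,\infty)$. If $f$ equals $f_-/f_-(x)$ to the left of $x$ and $f_+/f_+(x)$ to the right, then $m_-(x)-m_+(x)=b_{z,\R}(f,f)$ and $\|f\|_\R\asymp1$. This proves~\eqref{eqnm}. Finally, \eqref{eqnD} follows from
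\[
 D(z,x,x')=\frac{f_-(x')/f_-(x)-f_+(x')/f_+(x)}{m_-(x)-m_+(x)}.\qedhere
\]
\end{proof}

\begin{definition}\label{defDOS}
Let $\rho(X)$, $X\in\R$, be a Borel family of measures on $\R$. A family of pairs $(u^\eps,\mu^\eps)\in\cD_K$ has the {\em density of states} $\rho$ if for all $X<X'$
\[
 \eps\sum_\lambda\delta_\lambda\to\int_X^{X'}\rho(Y)\,dY
\]
vaguely as $\eps\to0$, where $\lambda$ runs through the Dirichlet eigenvalues on $[X/\eps,X'/\eps]$.
\end{definition}

We identify densities of states which agree for almost all $X$. Recall that the Riesz measure of a subharmonic function $g$ is $\frac{1}{2\pi}\Delta g$.

\begin{corollary}\label{corThouless}
Let $(u^\eps,\mu^\eps)\in\cD_K$ and $X<X'$, and let $g$ be subharmonic on $\C$. If $\eps\log|f^\eps_-(X'/\eps)/f^\eps_-(X/\eps)|\to g(z)$ for all non-real $z$, then the counting measures in Definition~\ref{defDOS} converge vaguely to the Riesz measure of $g$.
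\end{corollary}

\begin{proof}
The subharmonic functions $\eps\log|D^\eps(\,\cdot\,,X/\eps,X'/\eps)|$ are locally uniformly bounded from above by Gronwall's lemma and converge to $g$ almost everywhere by~\eqref{eqnD}. Hence they converge in $L^1_\loc(\C)$; see \cite[Theorem~4.1.9]{ho90}.
\end{proof}

A bound on the energy per unit length thus produces a spectral gap around zero. The converse is also true, and it will allow us to propagate the bound in time.

\begin{lemma}\label{lemGap}
If $d>0$ and the forms $b_{\pm d,\R}$ are non-negative, then $(u,\mu)\in\cD_{C_0/d^2}$ with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
For real $\varphi\in H^1(\R)$, the assumption gives $\int\varphi^2d\dip\leq d^{-2}\|\varphi\|_\R^2$ and $|\omega(\varphi^2)|\leq d^{-1}\|\varphi\|_\R^2$. The first inequality bounds $\dip$ on unit intervals. The second one with $\varphi=\E^{-|\,\cdot\,-x|/2}$ shows that $2|u(x)|\leq1/d$, and by polarization it implies $|\omega(\varphi_1\varphi_2)|\leq d^{-1}\|\varphi_1\|_\R\|\varphi_2\|_\R$. If $\chi$ is a translate of a fixed cutoff function, then
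\[
 \int\chi^2(u^2+u_x^2)\,dx=\omega(\chi\cdot\chi u)-2\int\chi\chi'uu_x\,dx\leq\frac{C_1}{d}\Bigl(\frac1d+\|\chi u_x\|_{L^2}\Bigr)
\]
with an absolute constant $C_1$, and the claim follows.
\end{proof}

\begin{proposition}\label{propBound}
A global conservative solution which starts in $\cD_{K_0}$ stays in $\cD_K$ for all times, where $K$ depends only on $K_0$.
\end{proposition}

\begin{proof}
Let $z=\pm\delta(K_0)/2$. At time zero, $f_-$ can be chosen positive. Extend it to a real solution $(F,G)^\top$ of~\eqref{eqnLax} and fix a bounded time interval containing zero, on which the solution stays in some $\cD_{K'}$. If $F$ is positive at a time in this interval, then $m=zG/F$ satisfies
\[
 m_\xi=\Bigl(\frac14-zU\Bigr)y_\xi-z^2n-2zU_\xi m-y_\xi m^2\leq\Bigl|\frac14-zU\Bigr|y_\xi+z^2n-\frac12y_\xi m^2.
\]
Let $C'$ bound the integral of the first two terms on the right over all intervals on which $y$ increases by one. Suppose that $m(\xi_0)\leq-C'-3$. On such an interval starting at $\xi_0$, the function $a=3+\frac12\int_{\xi_0}^\xi y_\xi m^2$ then satisfies $a\leq-m$ and hence $(1/a)_\xi\leq-y_\xi/2$, which is impossible. Integrating to the left excludes $m(\xi_0)\geq C'+3$. Thus $|zG|\leq(C'+3)F$. Since $B$ is bounded, $F$ remains positive during a time step which depends only on $K'$ and $z$. It follows that $F$ is positive at all times.

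For real $\varphi\in H^1(\R)$ with compact support, we may now test~\eqref{eqnSP} with $\varphi^2/f$ and obtain $b_{z,\R}(\varphi,\varphi)=\int(\varphi'-\varphi f'/f)^2dx\geq0$. It remains to apply Lemma~\ref{lemGap}.
\end{proof}

Now fix a global conservative solution in $\cD_K$. For $z\in\Omega_\delta\backslash\{0\}$, let $\psi(z,x,t)$ be the function from Lemma~\ref{lemLax} which equals $f_-/f_-(0)$ at time zero. By~\eqref{eqnTbound} and~\eqref{eqnm}, both $\psi$ and $\psi^{[1]}$ decay exponentially as $x\to-\infty$ at every time, so $\psi$ is always a multiple of $f_-$. In the same way, the evolution preserves the multiples of $f_+$. For $p=(x,t)$ we set
\[
 \ell(p,z)=\log|\psi(z,p)|,\qquad \tilde\ell(p,z)=\ell(p,z)+t\re\frac{1}{4z}.
\]
Given a speed $V>0$, we write $(x',t')\preceq(x,t)$ if $x-x'\geq V|t-t'|$.

\begin{proposition}\label{propell}
The function $\ell$ has the following properties.
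\begin{enumerate}
\item The function $\tilde\ell(p,\cdot\,)$ extends harmonically to $\Omega_\delta$ with $\tilde\ell(p,0)=x/2$. For $|z|\leq\delta/2$ and $x<x'$, the difference $\tilde\ell(x',t,z)-\tilde\ell(x,t,z)$ equals
\[
 \frac{x'-x}{2}-\re\Bigl(z\int_x^{x'}u(s,t)\,ds+z^2\mu([x,x'),t)\Bigr)+\OO\bigl(1+|z|^3(x'-x)\bigr).
\]
\item For all $p$, $q\in\R^2$ and $z\in\Omega_\delta\backslash\{0\}$,
\[
 \log\|\cT(z,p,q)\|=|\ell(p,z)-\ell(q,z)|+\OO(1).
\]
\item There is a $V$, depending only on $K$, such that $\ell(p,z)\geq\ell(q,z)-C$ whenever $q\preceq p$ and $z$ is non-real with $|z|\geq\delta/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The function $m_-$ solves the Riccati equation
\begin{equation}\label{eqnRic}
 dm_-=\Bigl(\frac14-zu-(m_-+zu_x)^2\Bigr)dx-z^2d\dip.
\end{equation}
The coefficients in $m_-=\frac12+zm_1+z^2m_2+\OO(z^3)$ are bounded on $\R^2$. The first order of~\eqref{eqnRic} reads $(m_1+u)'=-(m_1+u)$, so that $m_1=-u$. The second order then reads $m_2\,dx=-d\mu+d(u^2-m_2)$. Integrating $\psi_x/\psi=m_-+zu_x$ gives the expansion.

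The function $m=zG/F$ differs from $m_-\circ y$ by $z^2$ times a bounded quantity independent of $z$. Along a characteristic, the logarithmic derivative of $\E^{t/(4z)}\psi$ is $(1-2m)/(4z)$. It is therefore analytic on $\Omega_\delta$ and equals $U/2=y_t/2$ at $z=0$. Integrating along the characteristic through the origin and then in $x$ proves the first claim.

(ii) Let $S(p)$ be the matrix with columns $(1,m_-(p)/z)^\top$ and $(1,m_+(p)/z)^\top$. By~\eqref{eqnm}, this matrix and its inverse are bounded. The matrix $S(p)^{-1}\cT(z,p,q)S(q)$ is diagonal, its first entry is $\psi(z,p)/\psi(z,q)$, and the modulus of its determinant is comparable to one.

(iii) Let $j=\im(\bar FG)/\im(1/z)$. By~\eqref{eqnIm} and~\eqref{eqnEquiv}, we have $j\asymp|\psi(z,x,t)|^2$ at the label $\xi(x,t)$. From~\eqref{eqnLax} and $U_\xi^2\leq ny_\xi$ we get
\begin{align*}
 j_t&=\frac12\Bigl(U-\re\frac{1}{2z}\Bigr)|F|^2,\\
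 j_\xi&=\frac14y_\xi|F|^2+|z|^2\bigl(n|F|^2+2U_\xi\re(\bar FG)+y_\xi|G|^2\bigr)\geq\frac14y_\xi|F|^2.
\end{align*}
Let $M$ be a bound for $|u|$ on $\cD_K$ and $V=3M+2/\delta+1$. Go from $(x,t)$ to $(x+V\tau,t\pm\tau)$ by first keeping the label fixed and then increasing it. On the first part of this path, $j$ decreases by at most $\frac\tau2(M+1/\delta)\max|\psi|^2$. On the second part, it increases by at least $\frac\tau4(V-M)\min|\psi|^2$, where the extrema are taken along the path. As $\psi$ is continuous and has no zeros, the total change is non-negative for small $\tau>0$, locally uniformly in $(x,t)$. Hence $j(\xi(x,t),t)$ is non-decreasing with respect to $\preceq$.
\end{proof}

\section{The kinetic equation}\label{secKE}

In this section $\delta>0$ is arbitrary, and all functions of $z$ are real-valued and invariant under $z\mapsto\bar z$. We use standard facts about subharmonic functions from \cite{hake76}. Let $\cP$ be the space of functions on $\C^\times$ which are harmonic off the real line and are locally the difference of two bounded subharmonic functions. By the Riesz decomposition, they satisfy $f(\lambda)=\lim_{\tau\to0}f(\lambda+\I\tau)$ for every real $\lambda\neq0$, so we identify them with their restrictions to $\C\backslash\R$. For $f\in\cP$, the positive part $f^+$ is again locally a difference of bounded subharmonic functions, and Kato's inequality holds in the form
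\begin{equation}\label{eqnKato}
 \Delta f^+=\Delta f\ \text{ on }\{f>0\},\qquad \Delta f^+\geq0\ \text{ on }\{f\leq0\};
\end{equation}
see \cite{brpo04} and the maximum principle in \cite[Chapter~3]{guze17}.

\begin{lemma}\label{lemSign}
Let $f$ be harmonic on $\C\backslash\R$ and bounded near each non-zero real point. Then the following conditions on $\C^\times$ are equivalent:
\begin{enumerate}
\item $\Delta|f|\geq0$.
\item $\Delta f^+\geq0$ and $\Delta f^-\geq0$.
\item $f\in\cP$ and the measure $f\Delta f$ is non-negative.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions (ii) and (iii) are equivalent by~\eqref{eqnKato}, applied to $\pm f$, and (ii) implies (i). Assume (i). Bounded subharmonic functions are in $H^1_\loc$, so $f$ is locally in $H^1$ up to the real line from both sides. The two traces agree by symmetry, and hence $f\in H^1_\loc(\C^\times)$. Testing (i) with $\varphi\min(f^+/\tau,1)$, where $\varphi\geq0$ is a test function, yields
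\[
 \int\min(f^+/\tau,1)\,\nabla f^+\cdot\nabla\varphi\leq0.
\]
Now let $\tau\downarrow0$, and repeat the argument with $-f$.
\end{proof}

We denote the set of these functions by $\cK$. By (i), it is closed under multiplication by real numbers and under pointwise limits on $\C\backslash\R$ that are locally uniformly bounded on $\C^\times$. The next lemma is the source of all our uniqueness statements.

\begin{lemma}\label{lemComp}
Let $g_Y\in\cP$, $Y\in\R$, be such that $Y\mapsto g_Y(z)$ is continuous and non-decreasing for every $z\in\C^\times$ and onto $\R$ for non-real $z$. Suppose that $h_1-g_Y$ and $h_2-g_Y$ belong to $\cK$ for all $Y$. If $f=h_1-h_2$ extends harmonically to a neighborhood of zero with $f(0)=0$ and is the difference of two non-negative harmonic functions on the upper half-plane, then $f=0$.
\end{lemma}

\begin{proof}
As $Y\to\infty$, the subharmonic functions $(h_i-g_Y)^+$ decrease to a subharmonic function which vanishes off the real line and hence everywhere. Thus $h_i\leq\sup_Yg_Y$ on $\C^\times$, and likewise $h_i\geq\inf_Yg_Y$. By continuity in $Y$, the set $\{f>0\}$ is therefore the union of the sets $\{h_1>g_Y>h_2\}$ with rational $Y$. On each of them, Lemma~\ref{lemSign} gives $\Delta h_1\geq\Delta g_Y\geq\Delta h_2$. Exchanging $h_1$ and $h_2$, we conclude that $f\Delta f\geq0$. So $f^+$ and $f^-$ are subharmonic on $\C$.

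The Poisson representation shows that $f(rz)/r\to b\,|\im z|$ in $L^1_\loc(\C)$ as $r\to\infty$ for some $b\in\R$, and we may assume that $b\leq0$. By the mean value inequality, $f^+=o(|z|)$ and $f^-=\OO(|z|)$ at infinity. Caccioppoli's inequality then gives
\begin{equation}\label{eqnEE}
 E_+(r)E_-(r)=o(r^4),\quad\text{where}\quad E_\pm(r)=\int_{|z|<r}|\nabla f^\pm|^2.
\end{equation}
We finish with Carleman's method, in the form used in \cite{alcafr84}. Suppose that $f\neq0$. Then $f$ takes both signs arbitrarily close to zero, so that $E_\pm>0$. For almost every $r$, the restriction of $f$ to the circle $|z|=r$ is in $H^1$ and $E_\pm(r)\leq\int_{|z|=r}f^\pm\partial_rf^\pm$. In particular, the subsets of this circle where $f^\pm>0$ have lengths $\theta_\pm r>0$ with $\theta_++\theta_-\leq2\pi$. Wirtinger's inequality on their components yields $2\pi E_\pm(r)\leq\theta_\pm rE_\pm'(r)$. Hence
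\[
 \frac{(E_+E_-)'}{E_+E_-}\geq\frac{2\pi}{r}\Bigl(\frac{1}{\theta_+}+\frac{1}{\theta_-}\Bigr)\geq\frac4r,
\]
which contradicts~\eqref{eqnEE}.
\end{proof}

A density of states may have infinite mass, so the integral in~\eqref{eqnKin} needs a summation method. For a real Radon measure $\nu$ on $\Sigma_\delta$ with $\int\lambda^{-2}d|\nu|<\infty$, let
\[
 a_r(\nu)=\int\frac{r^2}{\lambda^2+r^2}\,\frac{d\nu(\lambda)}{\lambda},\qquad a(\nu)=\lim_{r\to\infty}a_r(\nu).
\]
If this limit exists in $\R$, we say that $L\nu$ exists and set
\begin{equation}\label{eqnL}
 L\nu(z)=-a(\nu)\re z+\int\Bigl(\log\Bigl|1-\frac z\lambda\Bigr|+\frac{\re z}{\lambda}\Bigr)d\nu(\lambda).
\end{equation}
This is just $\int\log|1-z/\lambda|\,d\nu(\lambda)$ when $\int|\lambda|^{-1}d|\nu|$ is finite.

\begin{lemma}\label{lemPot}
Let $M>0$.
\begin{enumerate}
\item If $g\geq-M$ is subharmonic on $\C$ and harmonic on $\Omega_\delta$, with $g(0)=0$ and $g=\OO(|z|)$, then $g=L\nu$, where $\nu$ is the Riesz measure of $g$.
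\item If $\nu\geq0$, $L\nu$ exists and $L\nu\geq-M$ on $\Sigma_\delta$, then
\[
 -M\leq L\nu(z)\leq C_\delta M(1+|z|),\qquad \int\frac{d\nu(\lambda)}{\lambda^2}+\sup_{r>0}|a_r(\nu)|\leq C_\delta M.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Hadamard's theorem, $g$ has the form~\eqref{eqnL} with some real number $a$ in place of $a(\nu)$. Its derivative in the real direction at $\I r$ is $a_r(\nu)-a$. The Poisson representation of $g+M$ shows that this derivative tends to zero as $r\to\infty$.

(ii) The function $L\nu$ is concave on $[-\delta,\delta]$ and non-decreasing in $|\im z|$, which gives the lower bound. Harnack's inequality bounds $L\nu+M$ and its derivatives on compact subsets of $\Omega_\delta$ by multiples of $M$. The Poisson representation then gives $L\nu+M\leq C_\delta M\im z$ for $\im z\geq|\re z|+1$ and a bound for the gradient on the imaginary axis. The upper bound follows by monotonicity in $|\im z|$. The last estimate holds because the second derivative of $L\nu$ at zero and its first derivative at $\I r$, both in the real direction, are $-\int\lambda^{-2}d\nu$ and $a_r(\nu)-a(\nu)$, where $a_0(\nu)=0$.
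\end{proof}

\begin{definition}\label{defWeak}
Let $\cS_\delta$ be the set of non-negative measures $\rho$ on $\Sigma_\delta$ for which $L\rho$ exists and $\gamma=\frac12+L\rho$ is non-negative. A Borel family $\rho_0(X)$, $X\in\R$, with values in some $\cS_\delta$ is called {\em admissible}.

A Borel family $\rho(X,T)$, $(X,T)\in\R^2$, with values in some $\cS_\delta$ is a {\em weak solution} of~\eqref{eqnKin} if there is a bounded Borel function $v$ on $\R^2\times\Sigma_\delta$ with the following properties.
\begin{enumerate}
\item The measures $\int_X^{X'}\rho(Y,T)\,dY$ are vaguely continuous in $T$, and one has $\rho_T+(v\rho)_X=0$ in the sense of distributions.
\item For almost all $(X,T)$, the function $L(v\rho)$ exists and
\begin{equation}\label{eqnState}
 v\gamma=\eta\ \text{ on }\Sigma_\delta,\quad\text{where}\quad \eta(z)=\re\frac{1}{4z}+L(v\rho)(z).
\end{equation}
\end{enumerate}
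\end{definition}

Equation~\eqref{eqnState} is the second equation in~\eqref{eqnKin}, rearranged. Away from the support of $\rho$, it defines the velocity of a trial peakon. Note that $\gamma$ may vanish on the support of $\rho$, as it does for soliton condensates. With an admissible family $\rho_0$ we associate the functions
\begin{equation}\label{eqng}
 g_Y(z)=\int_0^Y\Bigl(\frac12+L\rho_0(X)(z)\Bigr)dX,\quad Y\in\R.
\end{equation}
They satisfy the assumptions of Lemma~\ref{lemComp}, by Lemma~\ref{lemPot} and Harnack's inequality on $\Omega_\delta$.

\begin{theorem}\label{thmUniq}
Let $\rho_0$ be admissible. For each $(X,T)\in\R^2$ there is at most one function $h(X,T,\cdot\,)$ with the following two properties.
\begin{enumerate}
\item[(a)] The function $\tilde h=h+T\re\frac{1}{4z}$ is harmonic near zero, where it takes the value $X/2$, and it is the difference of two non-negative harmonic functions on the upper half-plane.
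\item[(b)] The function $h-g_Y$ belongs to $\cK$ for every $Y\in\R$.
\end{enumerate}
If $\rho$ is a weak solution of~\eqref{eqnKin} with $\rho(\,\cdot\,,0)=\rho_0$, then this function exists and
\begin{equation}\label{eqnhrho}
 h(X',T,\cdot\,)-h(X,T,\cdot\,)=\int_X^{X'}\Bigl(\frac12+L\rho(Y,T)\Bigr)dY
\end{equation}
for all $X$, $X'$ and $T$. In particular, there is at most one such weak solution.
\end{theorem}

\begin{proof}
The first claim is Lemma~\ref{lemComp}. So let $\rho$ be a weak solution and $V>\sup|v|$.

{\em Construction of $h$.} By~\eqref{eqnState}, the non-negative measures $(V\mp v)\rho$ satisfy
\[
 L\bigl((V\mp v)\rho\bigr)(\lambda)=(V\mp v)\gamma-\frac V2\pm\frac{1}{4\lambda}\geq-\frac V2-\frac{1}{4\delta},\quad\lambda\in\Sigma_\delta.
\]
Hence the bounds of Lemma~\ref{lemPot}~(ii) hold for them, uniformly for almost all $(X,T)$. For non-real $z$, we may therefore test the continuity equation with the function $\frac{r^2}{\lambda^2+r^2}\log|1-z/\lambda|$ and let $r\to\infty$. This gives $\gamma_T+\eta_X=0$, which extends to all $z\in\C^\times$ by dominated convergence. Thus there is a Lipschitz function $h(\,\cdot\,,z)$ on $\R^2$ with
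\[
 h_X=\gamma,\qquad h_T=-\eta,\qquad h(0,0,z)=0.
\]
We have $(V\partial_X\pm\partial_T)\tilde h=V/2+L((V\mp v)\rho)$. After mollifying in $(X,T)$ and passing to the limit, which is locally uniform in $z$, we see that for $q\preceq p$ the function $\tilde h(p,\cdot\,)-\tilde h(q,\cdot\,)$ is subharmonic and bounded from below on $\C$ and harmonic on $\Omega_\delta$. Any two points have a common predecessor, so $h(p,\cdot\,)\in\cP$ and (a) holds. Moreover, by~\eqref{eqnState} the function $h(\,\cdot\,,\lambda)$ is non-decreasing with respect to $\preceq$ for each $\lambda\in\Sigma_\delta$.

Identity~\eqref{eqnhrho} holds for almost every $T$. The Riesz measures of its two sides are vaguely continuous in $T$ and determine them by Lemma~\ref{lemPot}~(i). So it holds for every $T$, and in particular $h(Y,0,\cdot\,)=g_Y$. It remains to show that $h(p,\cdot\,)-h(q,\cdot\,)\in\cK$ for all points $p$ and $q$, which we now fix.

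{\em Renormalization.} Let $\chi\in C_c(\R)$, $\Phi\in C^1(\R)$ and
\[
 \theta(X,T,\lambda)=\chi(\lambda)\,\Phi\bigl(h(X,T,\lambda)-h(q,\lambda)\bigr).
\]
We claim that
\begin{equation}\label{eqnRen}
 \partial_T\int\theta\,d\rho+\partial_X\int\theta v\,d\rho=0.
\end{equation}
Replace $\lambda$ with $\lambda+\I\tau$ in the argument of $\Phi$. The left-hand side then equals
\[
 \int\chi(\lambda)\,\Phi'(\cdots)\bigl(v(\lambda)\gamma(\lambda+\I\tau)-\eta(\lambda+\I\tau)\bigr)d\rho(\lambda).
\]
This is justified by mollifying $h$ in $(X,T)$, because for almost all $(X,T)$ the mollifications of the harmonic functions $\gamma$ and $\eta$ converge locally uniformly on $\C\backslash\R$. As $\tau\to0$, the integrand tends to zero boundedly by~\eqref{eqnState}, which proves~\eqref{eqnRen}. By bounded pointwise limits, \eqref{eqnRen} remains true if $\Phi$ is the indicator function of $(-\infty,0]$ and $\chi$ is the indicator function of a bounded Borel set
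\[
 E\subseteq\{\lambda\in\Sigma_\delta:h(p,\lambda)>h(q,\lambda)\}.
\]

{\em The sign condition.} Let $N(X,T)$ be the Riesz measure of $h(X,T,\cdot\,)$, evaluated on $E$. This is a Lipschitz function with $N_X=\int_Ed\rho$ and $N_T=-\int_Ev\,d\rho$. By~\eqref{eqnRen}, there is also a Lipschitz function $k$ with $k_X=\int\theta\,d\rho$ and $k_T=-\int\theta v\,d\rho$. Since $0\leq\theta\leq\chi$, both $k$ and $N-k$ are non-decreasing with respect to $\preceq$. On the cone of points succeeding $p$ we have $\theta=0$, so $k$ is constant there. On the cone of points preceding $q$ we have $\theta=\chi$, so $N-k$ is constant there. For a common predecessor $p_-$ and a common successor $p_+$ of $p$ and $q$, it follows that
\[
 k(q)\leq k(p_+)=k(p),\qquad (N-k)(q)=(N-k)(p_-)\leq(N-k)(p).
\]
Adding these gives $N(q)\leq N(p)$. Thus $f=h(p,\cdot\,)-h(q,\cdot\,)$ satisfies $\Delta f\geq0$ on $\{f>0\}$. Exchanging $p$ and $q$, we obtain $f\Delta f\geq0$.
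\end{proof}

\begin{remark}
Condition (b) says that, for each $\lambda$, the Riesz measure of $h$ depends monotonically on the value of $h$, through a relation fixed by the initial data. A relation of this kind underlies the change of metric of Doyon, Spohn and Yoshimura \cite{dospyo18} and the fixed point problem in \cite{hudo24}. For single hump data it corresponds to the variational conditions of \cite{lale83}. In our setting the relation may be multivalued and the measures may be singular.
\end{remark}

\section{The inverse problem for the density of states}\label{secIP}

We call $(u,\mu)$ a {\em multi-peakon profile} if $u\in H^1(\R)$ and both $\omega$ and $\dip$ are finite sums of point masses. We need the following facts from \cite{ecko14}. The solutions $\phi_\pm$ of~\eqref{eqnSP} which equal $\E^{\mp x/2}$ near $\pm\infty$ have the Wronskian
\[
 W(z)=\prod_{\lambda\in\sigma}\Bigl(1-\frac z\lambda\Bigr),
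\]
where $\sigma$ is the spectrum. Each $\lambda\in\sigma$ has a norming constant $\varkappa_\lambda$ with $\lambda\varkappa_\lambda>0$, and all finite sets $\sigma\subset\R\backslash\{0\}$ together with all such numbers occur \cite[Theorem~4.3]{ecko14}. The rightmost point mass is located at $\log\sum_{\lambda\in\sigma}(\lambda\varkappa_\lambda)^{-1}$; see \cite[Lemma~4.1]{ecko14} and its proof. By \cite[Proposition~3.1]{ecko14}, the reflection $x\mapsto-x$ replaces $\varkappa_\lambda$ with $\dot W(\lambda)^2/\varkappa_\lambda$, where $\dot W=dW/dz$.

\begin{lemma}\label{lemBlock}
Every finite set $\sigma\subset\Sigma_\delta$ is the spectrum of a multi-peakon profile in $\cD_{C_0/\delta^2}$ all of whose point masses satisfy $\E^{|x|}\leq\sum_{\lambda\in\sigma}|\lambda\dot W(\lambda)|^{-1}$.
\end{lemma}

\begin{proof}
Choose $\lambda\varkappa_\lambda=|\lambda\dot W(\lambda)|$. These norming constants are invariant under reflection, which gives the bound on both sides. The form $b_{z,\R}$ is a finite rank perturbation of the inner product, is positive for $z=0$ and is degenerate only for $z\in\sigma$. So it is non-negative for $z=\pm\delta$, and Lemma~\ref{lemGap} applies.
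\end{proof}

The next lemma shows that the condition $\gamma\geq0$ allows the prescribed eigenvalues to fit into an interval of the prescribed length.

\begin{lemma}\label{lemDiscr}
For every $\rho\in\cS_\delta$ there are numbers $l_k\to\infty$ and finite sets $\sigma_k\subset\Sigma_\delta$ such that the corresponding polynomials $W_k$ satisfy
\[
 \sum_{\lambda\in\sigma_k}\frac{1}{|\lambda\dot W_k(\lambda)|}<\E^{l_k/2}\qquad\text{and}\qquad\frac{\log|W_k|}{l_k}\to L\rho
\]
locally uniformly on $\C\backslash\R$.
\end{lemma}

\begin{proof}
By a diagonal argument, we are free to approximate $L\rho$ locally uniformly on $\C\backslash\R$. For small $\theta>0$, we first replace $\gamma$ with
\[
 \frac\theta2+\frac{1-\theta}{\theta}\int_{1-\theta}^1\gamma(sz)\,ds.
\]
In view of Lemma~\ref{lemPot}, we may thus assume that $\gamma\geq\theta/2$ and that $\rho$ has a locally bounded density.

Next, let $R$ be large and write $\rho=\rho'+\rho''$, where $\rho'$ is the restriction of $\rho$ to $J=[-R,R']$ and $R'\geq R$. After a reflection of $\lambda$ if necessary, $a(\rho'')\geq0$ for $R'=R$. As $R'\to\infty$, the number $a(\rho'')$ decreases continuously. It tends to $-\infty$ if $\int_R^\infty d\rho/\lambda$ diverges, and it is at most $\int_{R'}^\infty d\rho/\lambda$ otherwise. Hence we can choose $R'$ with $0\leq a(\rho'')\leq R^{-2}$. Then $L\rho''\to0$ locally uniformly as $R\to\infty$, and $\log(1-s)\leq-s$ implies $L\rho''(\lambda)\leq-a(\rho'')\lambda\leq1/R$ on $J$. So it suffices to treat a measure $\rho$ with bounded density and compact support on which $\frac12+L\rho\geq\theta/4$.

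For large $l$ and $1\leq i\leq l\rho(\R)$, choose $\lambda_i$ in the support with $\rho((-\infty,\lambda_i])=i/l$. Then $l^{-1}\sum_i\delta_{\lambda_i}\to\rho$ weakly, which gives the required convergence. Since the density is bounded, $|\lambda_i-\lambda_j|\geq c\,|i-j|/l$ for some $c>0$. Therefore the terms with $|\lambda_i-\lambda_j|<r$ contribute only $\OO(r\log(1/r))$ to
\[
 \frac1l\log|\lambda_j\dot W(\lambda_j)|=\frac1l\sum_{i\neq j}\log\Bigl|1-\frac{\lambda_j}{\lambda_i}\Bigr|,
\]
and so this sum is $L\rho(\lambda_j)+o(1)$, uniformly in $j$. For large $l$ we conclude that $|\lambda_j\dot W(\lambda_j)|^{-1}\leq\E^{l/2-\theta l/8}$. As there are only $\OO(l)$ points, the claim follows.
\end{proof}

\begin{theorem}\label{thmIP}
Every admissible family $\rho_0$ is the density of states of a family of multi-peakon profiles in some $\cD_K$.
\end{theorem}

\begin{proof}
For $\rho\in\cS_\delta$, the two lemmas provide multi-peakon profiles whose point masses lie in $(-l_k/2,l_k/2)$. We call them blocks. Evaluating $W_k=\phi_-\phi_+(m_--m_+)$ at $l_k/2$ and using Lemma~\ref{lemWeyl}, we find for non-real $z$ that
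\begin{equation}\label{eqnBlock}
 \log|D(z,-l_k/2,l_k/2)|=\frac{l_k}{2}+\log|W_k(z)|+\OO(1)=l_k\gamma(z)+o(l_k).
\end{equation}
Now translate finitely many blocks of length at least one to disjoint intervals and add their measures $\omega$ and $\dip$. Outside of its interval, the function $u$ of a block is a bounded multiple of $\E^{-d}$, where $d$ is the distance to the interval. Hence the sum lies in $\cD_K$, where $K$ depends only on $\delta$. The left-hand side of~\eqref{eqnBlock} depends only on the point masses inside the interval. By~\eqref{eqnD}, the function $\log|f_-|$ of the sum therefore increases across each block by $l_k\gamma+o(l_k)$.

Suppose that $\rho_0$ is a step function with compact support. Stretch each step by the factor $1/\eps$ and fill it with as many copies of the corresponding $k$-th block as fit. If $k\to\infty$ slowly enough as $\eps\to0$, the remaining gaps are negligible and
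\begin{equation}\label{eqnInit}
 \eps\log|f^\eps_-(Y/\eps)/f^\eps_-(0)|\to g_Y(z)
\end{equation}
locally uniformly on $\R\times(\C\backslash\R)$. In general, averages of $\rho_0$ over intervals belong to $\cS_\delta$ by Lemma~\ref{lemPot}. So the function~\eqref{eqng} is a locally uniform limit of those of step functions, and a diagonal argument gives~\eqref{eqnInit} again. It remains to apply Corollary~\ref{corThouless}.
\end{proof}

\section{The hydrodynamic limit}\label{secHL}

We now turn to the main result. Let $(u^\eps,\mu^\eps)$ be global conservative solutions whose initial data lie in a fixed set $\cD_{K_0}$. By their density of states at time $T$ we mean that of the pairs $(u^\eps(\,\cdot\,,T/\eps),\mu^\eps(\,\cdot\,,T/\eps))$.

\begin{theorem}\label{thmHL}
Every sequence $\eps\to0$ has a subsequence along which the density of states exists at time zero. If it exists at time zero, then it is admissible, it exists at every time $T\in\R$, and it is the unique weak solution $\rho$ of~\eqref{eqnKin} with this initial value. Moreover, for all $X<X'$ and all $T$,
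\begin{align}
 \int_X^{X'}u^\eps(Y/\eps,T/\eps)\,dY&\to\int_X^{X'}\!\int\frac{d\rho(Y,T)(\lambda)}{\lambda}\,dY,\label{eqnulim}\\
 \eps\,\mu^\eps([X/\eps,X'/\eps),T/\eps)&\to\int_X^{X'}\!\int\frac{d\rho(Y,T)(\lambda)}{2\lambda^2}\,dY,\label{eqnmulim}
\end{align}
where the inner integral in~\eqref{eqnulim} stands for $a(\rho(Y,T))$.
\end{theorem}

\begin{proof}
{\em Compactness.} By Proposition~\ref{propBound}, all solutions stay in one set $\cD_K$. Let $\delta$ and $V$ be the corresponding constants from Section~\ref{secWS}. For $p=(X,T)$ we set $h^\eps(p,z)=\eps\ell^\eps(p/\eps,z)$ and $\tilde h^\eps=h^\eps+T\re\frac{1}{4z}$. From~\eqref{eqnTbound}, Proposition~\ref{propell} and the maximum principle on $|z|\leq\delta/2$, we obtain
\begin{equation}\label{eqnLip}
 |\tilde h^\eps(p,z)-\tilde h^\eps(q,z)|\leq C_K(1+|z|)\,|p-q|+\OO(\eps),
\end{equation}
where the error is locally uniform on $\Omega_\delta$. These functions are harmonic in $z$ and vanish for $p=0$. Along a subsequence of any given sequence, they therefore converge locally uniformly on $\R^2\times\Omega_\delta$ to a function $\tilde h=h+T\re\frac{1}{4z}$, which satisfies~\eqref{eqnLip} without the error term. We have $\tilde h(p,0)=X/2$, and $h$ is non-decreasing in $X$ by~\eqref{eqnm}. For non-real $z$ with $|z|\geq\delta/2$, it is also non-decreasing with respect to $\preceq$.

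The functions $\eps\log\|\cT^\eps(z,p/\eps,q/\eps)\|$ are subharmonic and locally uniformly bounded on all of $\C^\times$. By Proposition~\ref{propell}~(ii), they converge to $|h(p,z)-h(q,z)|$ off the real line. Hence
\begin{equation}\label{eqnKey}
 h(p,\cdot\,)-h(q,\cdot\,)\in\cK,\qquad p,\,q\in\R^2.
\end{equation}

{\em The density of states.} For $X<X'$, the function $\tilde h(X',T,\cdot\,)-\tilde h(X,T,\cdot\,)$ is non-negative and thus subharmonic on $\C$ by~\eqref{eqnKey}. For every $T$ and almost every $X$, the derivative $\gamma=\tilde h_X$ exists for a countable dense set of $z\in\Omega_\delta$. It then exists for all $z\in\Omega_\delta$, as the difference quotients are locally bounded and harmonic. It extends to a non-negative subharmonic function with $\gamma(0)=1/2$ and $\gamma\leq C_K(1+|z|)$. By Lemma~\ref{lemPot}, we have $\gamma=\frac12+L\rho$ with $\rho=\rho(X,T)\in\cS_\delta$. Where the derivative does not exist, we set $\rho=0$. By Corollary~\ref{corThouless}, $\rho(\,\cdot\,,T)$ is the density of states at time $T$ along our subsequence. The continuity in Definition~\ref{defWeak}~(i) follows from~\eqref{eqnLip}.

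{\em The kinetic equation.} By Rademacher's theorem and the same argument, $\tilde h(\,\cdot\,,z)$ is differentiable at almost every point simultaneously for all $z\in\Omega_\delta$. Fix such a point and put $\eta=-h_T$. Difference quotients in~\eqref{eqnKey} show that
\begin{equation}\label{eqnKeyInf}
 s\gamma-\eta\in\cK,\qquad s\in\R.
\end{equation}
The functions $V\gamma\mp\eta\in\cK$ are non-negative for $|z|>\delta/2$ and hence subharmonic there. So Lemma~\ref{lemPot}~(i) applies to $V(\gamma-\frac12)\mp(\eta-\re\frac{1}{4z})$. It shows that $\eta=\re\frac{1}{4z}+L(v\rho)$ for a function $v$ with $|v|\leq V$. Differentiating the measures along dyadic intervals, we can take $v$ to be a Borel function of $(X,T,\lambda)$. Applying $\Delta$ to $\gamma_T+\eta_X=0$ gives the continuity equation.

By~\eqref{eqnKeyInf} and Lemma~\ref{lemSign}, for $\rho$-almost every $\lambda$ and all rational $s$ we have
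\[
 \bigl(s\gamma(\lambda)-\eta(\lambda)\bigr)\bigl(s-v(\lambda)\bigr)\geq0.
\]
Letting $s\to v(\lambda)$ from both sides yields $v\gamma=\eta$ almost everywhere with respect to $\rho$. We may therefore redefine $v$ as $\eta/\gamma$ wherever $\gamma>0$, without changing $v\rho$. Since $|\eta|\leq V\gamma$ on $\Sigma_\delta$, the new function is bounded and satisfies~\eqref{eqnState} on all of $\Sigma_\delta$. Thus $\rho$ is a weak solution.

{\em Conclusion.} The left-hand sides of~\eqref{eqnulim} and~\eqref{eqnmulim} are bounded. Their limits along our subsequence are identified by comparing Proposition~\ref{propell}~(i) with
\[
 \gamma(z)=\frac12-\re\Bigl(a(\rho)z+z^2\int\frac{d\rho(\lambda)}{2\lambda^2}\Bigr)+\OO(|z|^3).
\]
If the density of states exists at time zero, then all weak solutions obtained in this way have the same initial value. By Theorem~\ref{thmUniq} they coincide, and so the whole family converges.
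\end{proof}

\begin{corollary}\label{corWP}
The kinetic equation~\eqref{eqnKin} has exactly one global weak solution for every admissible initial value. This solution is the density of states of a family of global conservative multi-peakon solutions.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thmHL} to the initial data from Theorem~\ref{thmIP}.
\end{proof}

For slowly varying initial data, the density of states can be computed.

\begin{proposition}\label{propSlow}
Suppose that $u^\eps(\,\cdot\,/\eps,0)\to w_0$ in $L^2_\loc(\R)$ and that, at time zero,
\begin{equation}\label{eqnSlow}
 \eps\int_{|x|\leq R/\eps}\bigl((u^\eps_x)^2dx+d\dip^\eps\bigr)\to0,\qquad R>0.
\end{equation}
Then the density of states exists and corresponds to
\begin{equation}\label{eqngZD}
 g_Y(z)=\re\int_0^Y\sqrt{\frac14-zw_0(X)}\,dX.
\end{equation}
For every $T\in\R$, the functions $u^\eps(\,\cdot\,/\eps,T/\eps)$ converge weak$^*$ in $L^\infty(\R)$ to
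\begin{equation}\label{eqnwbar}
 \bar w(X,T)=-\frac{\partial}{\partial X}\,\frac{\partial\tilde h}{\partial\lambda}(X,T,\lambda)\Big|_{\lambda=0},
\end{equation}
where $h$ is the unique function with the properties (a) and (b) of Theorem~\ref{thmUniq}.
\end{proposition}

\begin{proof}
We work at time zero and drop the index $\eps$. Let $z$ be real and so small that $m_-$ and $k=\sqrt{1/4-zu}$ are at least $1/4$. By~\eqref{eqnRic}, the bounded function $r=m_--k$ satisfies
\[
 dr=-(m_-+k)\,r\,dx-(2zm_-u_x+z^2u_x^2+k')\,dx-z^2d\dip.
\]
Consequently,
\[
 |r(x)|\leq C\int_{(-\infty,x)}\E^{-\frac{x-s}{2}}\bigl((|u_x|+u_x^2)\,ds+d\dip(s)\bigr).
\]
By~\eqref{eqnSlow} and the Cauchy--Schwarz inequality, $\eps\int_{|x|\leq R/\eps}|r|\,dx\to0$. It follows that $h^\eps(Y,0,z)=\eps\int_0^{Y/\eps}(m_-+zu_x)\,dx$ converges to~\eqref{eqngZD}. A harmonic function which is invariant under conjugation is determined by its values on a real interval, so by~\eqref{eqnLip} the convergence extends to all non-real $z$. The claims now follow from Corollary~\ref{corThouless}, Theorem~\ref{thmHL} and~\eqref{eqnhrho}.
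\end{proof}

\begin{corollary}\label{corZD}
Let $w_0$ belong to $H^1(\R)$, or let it be periodic and locally in $H^1$. For every $T\in\R$, the conservative solutions of~\eqref{eqnCHeps} with initial value $w_0$ and no concentrated initial energy converge weak$^*$ in $L^\infty(\R)$ to the function~\eqref{eqnwbar} as $\eps\to0$.
\end{corollary}

\begin{proof}
The data $u^\eps(x,0)=w_0(\eps x)$ lie in a fixed set $\cD_{K_0}$, and the left-hand side of~\eqref{eqnSlow} is $\eps^2\int_{-R}^Rw_0'(X)^2dX$.
\end{proof}

\begin{corollary}\label{corStep}
Let $(u,\mu)$ be a global conservative solution such that $u(x,0)\to c_\pm$ as $x\to\pm\infty$ and the measure $u_x^2\,dx+d\dip$ is finite at time zero. As $t\to\infty$, the functions $X\mapsto u(Xt,t)$ converge weak$^*$ in $L^\infty(\R)$ to $\bar w(\,\cdot\,,1)$, where $w_0(X)=c_\pm$ for $\pm X>0$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{propSlow} to the constant family $(u,\mu)$ and set $\eps=1/t$.
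\end{proof}

\begin{remark}
For smooth step-like data under a positivity condition on the momentum, Minakov \cite{mi16} obtained finer, pointwise asymptotics by the Riemann--Hilbert method. Our results concern weak limits only. They give no rate of convergence and do not describe the phases of the microscopic oscillations.
\end{remark}

\appendix

\section{A peakon--antipeakon step}\label{App}

We compute the limit in Corollary~\ref{corStep} for $c_-=1$ and $c_+=-1$. In the variable $c=1/(2z)$, we have $g_Y=\frac Y2\re\sqrt{1\pm2/c}$ for $\pm Y>0$. For $Y>0$, this function vanishes on $[-2,0)$, which carries its Riesz measure, and for $Y<0$ the same is true on $(0,2]$. By Lemma~\ref{lemSign}, a function $h\in\cP$ which is harmonic off $[-2,2]$ therefore satisfies condition (b) if $h\Delta h=0$ and
\begin{equation}\label{eqnSignorini}
 h\leq0\leq\Delta h\ \text{ on }[-2,0),\qquad \Delta h\leq0\leq h\ \text{ on }(0,2].
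\end{equation}

For $\beta\in(0,2]$, let $\varphi(s)=\sqrt{(\beta-s)/(4-s^2)}$ and
\[
 r(\beta)=\frac{\int_0^\beta(s+\beta/2)\,\varphi(s)\,s^{-1/2}ds}{1+\int_0^\beta(\varphi(0)-\varphi(s))\,s^{-3/2}ds}.
\]
The function $\varphi$ is decreasing and $\varphi(s)\geq\frac12\sqrt{\beta-s}$, with equality at zero. Inserting this lower bound gives $r(\beta)\geq\frac38\beta^2$, so that $s^2+\beta s/2+r(\beta)$ is positive on $\R$. On the upper half-plane, define
\[
 h=-\frac12\re\int_2^cR(s)\,ds,\qquad R(s)=\frac{s^2+\beta s/2+r(\beta)}{s}\sqrt{\frac{s-\beta}{s(s^2-4)}},
\]
where the root is positive for $s>2$, and extend $h$ by symmetry.

The boundary values of $R$ are real on $(0,\beta)$ and off $[-2,2]$, so $h$ is harmonic there. On $(\beta,2)$ they are negative multiples of $\I$, so that $h=0$ and $\Delta h\leq0$. On $(0,\beta)$ they are positive, so that $h>0$. On $(-2,0)$ they are positive multiples of $\I$, so that $\Delta h\geq0$ and $h$ is constant. This constant is the finite part of $\frac12\int_0^\beta R(s)\,ds$, which vanishes by the choice of $r(\beta)$. The singularities of $R$ at $\pm2$ are at most inverse square roots. Hence $h\in\cP$, $h\Delta h=0$ and~\eqref{eqnSignorini} holds.

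Near infinity, $R(s)=1+(2+r(\beta)-\frac38\beta^2)s^{-2}+\OO(s^{-3})$. Therefore,
\begin{equation}\label{eqnExp}
 h+\re\frac{1}{4z}=\frac{X(\beta)}{2}+\Bigl(2+r(\beta)-\frac38\beta^2\Bigr)\re z+\OO(|z|^2)
\end{equation}
as $z\to0$, where
\[
 X(\beta)=2-\int_2^\infty(R(s)-1)\,ds.
\]
The left-hand side of~\eqref{eqnExp} is bounded up to a multiple of the non-negative function $\re c^{-1/2}$. So condition (a) holds as well, and $h=h(X(\beta),1,\cdot\,)$ by Theorem~\ref{thmUniq}. As $h$ determines $\beta$, the continuous function $X$ is injective. For $\beta\to0$ we have $r(\beta)\to0$ and $X(\beta)\to0$. For $\beta=2$ the integrals are elementary and give $r(2)=2$, $h=\frac12\re\bigl((2-c)\sqrt{1+2/c}\bigr)$ and $X(2)=1$. Thus $X$ maps $(0,2]$ increasingly onto $(0,1]$, and~\eqref{eqnwbar} yields
\begin{equation}
 \lim_{t\to\infty}\frac1t\int_0^{X(\beta)t}u(x,t)\,dx=\frac38\beta^2-r(\beta),\qquad\beta\in(0,2].
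\end{equation}

For $X\geq1$, the function $h(1,1,\cdot\,)+(X-1)g_1$ satisfies (a) and (b), so that $\bar w(X,1)=-1$. Furthermore, $\bar w$ is odd in $X$, because $-h(-X,T,-z)$ has the same two properties as $h(X,T,z)$. The initial step therefore spreads over the region $|x|<t$, and the mean of $u$ over $(0,t)$ tends to $-1/2$. In particular, the limit is not the entropy solution of $w_T+3ww_X=0$, which is the stationary step.

\end{document}
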